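\documentclass[11pt]{amsart}

\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Cal}{\mathcal{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\overline{\partial}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}

\allowdisplaybreaks

\begin{document}

\title[Einstein metrics and positive holomorphic sectional curvature]{On non-homogeneous K\"ahler--Einstein manifolds with positive holomorphic sectional curvature}
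\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32Q10, 32Q20, 53C55, 14J45}
\keywords{K\"ahler--Einstein metrics, positive holomorphic sectional curvature, K\"ahler $C$-spaces, Kronecker moduli spaces}

\begin{abstract}
We show that a compact K\"ahler--Einstein manifold with positive holomorphic sectional curvature need not be homogeneous, even if its second Betti number is one. The examples are Kronecker moduli spaces with many arrows, and their pinching is bounded below independently of the number of arrows. With no condition on the Betti number, there are examples in every dimension at least five.
\end{abstract}

\maketitle

\section{Introduction}

Write $\mathcal{K}_n$ for the class of $n$-dimensional K\"ahler $C$-spaces, that is, rational homogeneous manifolds. Write $\mathcal{E}_n$ for the class of compact complex $n$-folds that carry a K\"ahler--Einstein metric with positive holomorphic sectional curvature $H$. The inclusion $\mathcal{K}_n\subset\mathcal{E}_n$ was conjectured by Ni and Zheng \cite[Conjecture 1.8]{NZ} and recently proved by Li and Petersen \cite{LP}, after partial results of Itoh \cite{Itoh} and Lohove \cite{Lohove}. The converse question, whether $\mathcal{E}_n=\mathcal{K}_n$, belongs to the search for a curvature characterization of K\"ahler $C$-spaces described in \cite{NZ, LP}. To our knowledge, no non-homogeneous member of $\mathcal{E}_n$ has been exhibited.

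There is some evidence for equality. By Mok and Zhong \cite{MZ}, a compact K\"ahler--Einstein manifold with nonnegative bisectional curvature is locally symmetric. Equality is also elementary for $n=2$. Indeed, let $\Ric=g$ and let $e_1,e_2$ be a unitary frame. The mean of $H(e_1+e^{\sqrt{-1}\theta}e_2)$ over $\theta$ is $1-\frac12H(e_1)$, so $H>0$ forces $H<2$. The Gauss--Bonnet theorem then excludes $(-1)$-curves, and only $\PP^2$ and $\PP^1\times\PP^1$ remain.

Without the Einstein condition, non-homogeneous examples go back to Hitchin \cite{Hitchin}, and by work of Zhang \cite{Zhang} every rational surface has a K\"ahler metric with $H>0$. Two earlier results come closest to our question. Yang and Zheng \cite{YZ} found that some of the Koiso--Cao K\"ahler--Ricci solitons have $H>0$, but the underlying manifolds admit no K\"ahler--Einstein metric. Li and Petersen \cite[Theorem 1.3]{LP} constructed a non-homogeneous K\"ahler--Einstein $13$-fold with $b_2=3$ whose Calabi operator satisfies the same bounds as that of a $C$-space. Here the Calabi operator $\Cal$ is the curvature tensor regarded as a Hermitian endomorphism of $S^2T^{1,0}$. Those bounds do not determine the sign of $H$.

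We prove that the answer is negative even when $b_2=1$. Fix coprime integers $2\le a<b$. Let $M_N$ be the Kronecker moduli space of stable $N$-tuples of linear maps $\CC^a\to\CC^b$, taken up to change of bases. For large $N$ it is a Fano manifold of dimension $Nab-a^2-b^2+1$ with $b_2=1$ \cite[Corollary 5.2]{FRS}. We normalize curvature so that the metric with potential $\log(1+|z|^2)$ has $H=2$.

\begin{theorem}\label{main}
There is a constant $C$, depending only on $a$ and $b$, such that for all sufficiently large $N$ the manifold $M_N$ has a K\"ahler metric $g$ with
$$\Ric(g)=Ng,\qquad \frac{2}{ab}-\frac CN\le H\le 4a-2+\frac CN,\qquad \|\Cal\|\le C.$$
The tangent bundle of $M_N$ is not nef. In particular, $M_N$ is not homogeneous.
\end{theorem}

For $(a,b)=(2,3)$, the ratio $\min H/\max H$ thus exceeds $1/19$ for all large $N$. If larger $b_2$ is allowed, one can reach low dimensions with the explicit metrics of Sakane and Koiso--Sakane \cite{Sakane, KS}.

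\begin{theorem}\label{low}
For $k\ge2$, the K\"ahler--Einstein metric on the $\PP^1$-bundle $\PP(\OO\oplus\OO(-1,1))$ over $\PP^k\times\PP^k$ has $H>0$. Consequently, $\mathcal{E}_n\ne\mathcal{K}_n$ for every $n\ge5$.
\end{theorem}

Other conditions studied in connection with $C$-spaces are the positivity of the orthogonal Ricci curvature $\Ric^\perp=\Ric-H$ on unit vectors, and of the cross quadratic bisectional curvature $\mathrm{CQB}$ and its dual ${}^d\mathrm{CQB}$. For Einstein metrics, the last two are described by \cite[(2.3)]{LP}.

\begin{fact}
If $\Ric(g)=\lambda g$ with $\lambda>0$, then $\mathrm{CQB}$ and ${}^d\mathrm{CQB}$ are both positive if and only if the spectrum of $\Cal$ lies in $(-\lambda,\lambda)$.
\end{fact}

Theorem \ref{main} therefore shows that all these conditions together still do not force homogeneity.

\begin{corollary}
There are non-homogeneous Fano manifolds with $b_2=1$ on which $H$, $\Ric^\perp$, $\mathrm{CQB}$ and ${}^d\mathrm{CQB}$ of a K\"ahler--Einstein metric are all positive.
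\end{corollary}

The metrics in Theorem \ref{main} are not explicit. We start from the K\"ahler quotient metric $\omega_0$, which has $H>0$, and look for the Einstein metric in the form $N\omega_0+\ddb\varphi$ with $\varphi$ bounded. The large first term then controls the curvature. As $N\to\infty$, the Monge--Amp\`ere equation turns into a linear first order equation on a fixed convex set, and this lets us solve it to any order in $1/N$. Combining approximate solutions of high order with a polynomial bound for the inverse of the linearization is a known scheme for adiabatic limits; see Fine \cite{Fine}. Here the dimension grows with $N$, so we use the maximum principle and Wang's dimension-free Harnack inequality \cite{Wang} in place of Sobolev and Schauder estimates.

We do not know whether $\mathcal{E}_n=\mathcal{K}_n$ for $n=3,4$, or whether a member of $\mathcal{E}_n$ can have nontrivial deformations.

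\section{Proof of Theorem \ref{main}}

Let $A=\CC^a$, $B=\CC^b$ and $U=\Hom(A,B)$, with the standard Hermitian products, and put $m=ab$. Let $G$ be the image of $\GL(A)\times\GL(B)$ in $\GL(U)$, and let $K$ be its intersection with the unitary group. Both groups act irreducibly on $U$. The Lie algebra $\fg$ of $G$ is the complexification of the space $\fp\subset\Herm(U)$ of maps $u\mapsto\beta u+u\alpha$ with $\alpha,\beta$ Hermitian. This space contains the identity $1$ and has dimension $d=a^2+b^2-1$.

A subrepresentation of $Z=(Z_1,\dots,Z_N)\in U^N$ is a pair of subspaces $F=(A_0,B_0)$ with $Z_iA_0\subset B_0$ for all $i$. The tuple $Z$ is stable if
$$\theta(F)=b\dim A_0-a\dim B_0$$
is negative for every proper nonzero $F$. From now on we also view $Z$ as a linear map $\CC^N\to U$, so that $ZZ^*\in\Herm(U)$. Consider the compact convex set
$$D=\{\rho\in\Herm(U):\ \rho\ge0,\ \tr(\rho\xi)=\tr\xi\ \text{ for all }\xi\in\fp\},$$
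and call $Z$ \emph{balanced} if $ZZ^*\in D$. As $a$ and $b$ are coprime, King's results \cite{King} give the following. The stable tuples form a principal $G$-bundle over a connected projective manifold $M_N$, of dimension $n=Nm-d$. Balanced tuples are stable, and the balanced tuples in a stable $G$-orbit form exactly one $K$-orbit.

The group $\GL_N$ acts on $M_N$ through $\CC^N$. At a balanced $Z$ we identify $T^{1,0}M_N$ with $(\fg Z)^\perp\subset U^N$. We always assume $N>9m+d$.

\subsection{Two algebraic properties}

\begin{lemma}\label{alg}
The tangent bundle of $M_N$ is not nef, and $M_N$ has no nonzero $\mathrm{U}(N)$-invariant holomorphic vector field.
\end{lemma}

\begin{proof}
Choose $0<a'<a$ and $0<b'<b$ with $ba'-ab'=-1$. Split $A=A'\oplus A''$ and $B=B'\oplus B''$ with $\dim A'=a'$ and $\dim B'=b'$, and fix $0\ne e\in\Hom(A'',B')$. Let $Z(s,t)$ be the tuple that consists of a basis of $\Hom(A',B')\oplus\Hom(A'',B'')$, the two maps $se$ and $te$, and zeros. It has the subrepresentation $E'=(A',B')$ with $\theta(E')=-1$, and the quotient $E''$ has $\theta(E'')=1$.

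A subrepresentation of $E'$ has the form $(0,B_0)$ or $(A_0,B')$, and similarly for $E''$. So nonzero subrepresentations of $E'$ have $\theta\le-1$, and proper subrepresentations of $E''$ have $\theta\le0$. If $F$ violates the stability of $Z(s,t)$, then $\theta(F)\ge1$ by coprimality, and hence $F$ is a complement of $E'$. The maps $se$ and $te$ vanish on $E'$ and on $F\cong E''$, which forces $s=t=0$. Thus $Z(s,t)$ is stable for $(s,t)\ne0$.

Let $g_\lambda\in G$ be given by $\lambda$ on $A',B'$ and by $1$ on $A'',B''$. Then $Z(\lambda s,\lambda t)=g_\lambda Z(s,t)$, so we obtain a map $c:\PP^1\to M_N$ and an exact sequence
$$0\longrightarrow\mathcal{G}\longrightarrow\mathcal{U}^{\oplus N}\longrightarrow c^*TM_N\longrightarrow0 .$$
Here $\mathcal G$ and $\mathcal U$ are the sums of the bundles $\OO(w)$, where $w\in\{-1,0,1\}$ runs over the weights of $g_\lambda$ on $\fg$ and on $U$. The weight $-1$ occurs on $\Hom(A',B'')\subset U$. Therefore
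$$h^1(c^*TM_N(-1))\ge N\,h^1(\mathcal U(-1))-h^1(\mathcal G(-1))\ge N-d>0,$$
and $c^*TM_N$ has a summand of negative degree.

A $\mathrm U(N)$-invariant holomorphic vector field is $\GL_N$-invariant. Every surjective $Z:\CC^N\to U$ is stable. Write $\CC^N=U\oplus\ker Z$ in such a way that $Z$ is the projection. The stabilizer of $[Z]$ in $\GL_N$ contains $G\times\GL(\ker Z)$, which acts in the natural way on
$$T_{[Z]}M_N=(\End U)/\fg\ \oplus\ \Hom(\ker Z,U).$$
There is no nonzero fixed vector, because $G$ is reductive and the $G$-invariant elements of $\End U$ are the scalars, which lie in $\fg$. So the field vanishes on a nonempty open set, and hence everywhere.
\end{proof}

\subsection{The quotient metric}

For $\rho\in\Herm(U)$, let $q_\rho$ be the quadratic form $q_\rho(\xi)=\tr(\rho\xi^2)$ on $\fp$. We write $\|\xi\|$ for the operator norm.

\begin{lemma}\label{gram}
For $\rho\in D$ and $\xi\in\fp$ we have $\|\xi\|^2\le(2a-1)\,q_\rho(\xi)$.
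\end{lemma}

\begin{proof}
In suitable unitary bases of $A$ and $B$, the matrix units $e_{ij}\in U$ ($i\le a$, $j\le b$) are eigenvectors of $\xi$ with eigenvalues $\alpha_i+\beta_j$. Put $r_{ij}=\langle\rho e_{ij},e_{ij}\rangle$. Then
$$q_\rho(\xi)=\sum r_{ij}(\alpha_i+\beta_j)^2,\qquad r_{ij}\ge0,\quad\sum_jr_{ij}=b,\quad\sum_ir_{ij}=a .$$
These constraints define a transportation polytope, and its vertices are integral. By linearity we may assume that the $r_{ij}$ are integers. Join $i$ to $j$ when $r_{ij}\ge1$. A component of this bipartite graph with $k$ rows and $l$ columns satisfies $kb=la$, so the graph is connected. Every $\alpha_i+\beta_j$ is then an alternating sum of the eigenvalues along a path with at most $2a-1$ edges, and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

For stable $Z$ put
$$\Phi(Z)=\min_{g\in G}\big(|gZ|^2-\log|\det\nolimits_U g|^2\big)=\min_{\xi\in\fp}\big(\langle e^\xi Z,Z\rangle-\tr\xi\big).$$
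The critical points of the first expression are the $g$ for which $gZ$ is balanced. They are minima, by convexity along the curves $e^{t\xi}g$. Lemma \ref{gram} and the implicit function theorem show that $\Phi$ is smooth. Since $\Phi(gZ)=\Phi(Z)+\log|\det g|^2$, the form $\ddb\Phi$ descends to a closed $\mathrm U(N)$-invariant form $\omega_0$ on $M_N$.

Fix a $K$-invariant convex open neighborhood $\Omega$ of $D$ in the affine space $1+\fp^\perp$ on which $q_\rho$ is positive definite. Let $\mathcal S$ be the space of $K$-invariant smooth real functions on $\Omega$. A function $\varphi\in\mathcal S$ defines a smooth function on every $M_N$, again denoted by $\varphi$, with value $\varphi(ZZ^*)$ at a balanced $Z$. An example is $h(\rho)=\log\det q_\rho$, computed in a fixed basis of $\fp$.

The next lemma is a special case of standard formulas for K\"ahler quotients; compare \cite{Futaki} for the Ricci curvature and \cite{Zhang} for $H$ in the toric case.

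\begin{lemma}\label{quot}
The form $\omega_0$ is K\"ahler, and at a balanced $Z$ it is the standard metric of $(\fg Z)^\perp$. It satisfies
$$\frac2m\le H\le4a-2,\qquad\|\Cal\|\le2d(2a-1),\qquad\Ric(\omega_0)=N\omega_0+\ddb h .$$
\end{lemma}

\begin{proof}
Let $Z$ be balanced and $\rho=ZZ^*$. The map $W\mapsto[Z+W]$, for small $W\in(\fg Z)^\perp$, is a holomorphic chart. We have
\begin{align*}
\langle e^\xi(Z+W),Z+W\rangle-\tr\xi={}&m+|W|^2+\tfrac12q_\rho(\xi)+\langle\xi W,W\rangle\\
&+O(|\xi|^3+|\xi|^2|W|).
\end{align*}
The minimizing $\xi$ is therefore $O(|W|^2)$. If $\xi_1,\dots,\xi_d$ is a $q_\rho$-orthonormal basis of $\fp$, we get
$$\Phi(Z+W)=m+|W|^2-\frac12\sum_\nu\langle\xi_\nu W,W\rangle^2+O(|W|^5).$$
So the chart is a normal coordinate system, and
$$R_{W\overline WW\overline W}=2\sum_\nu\langle\xi_\nu W,W\rangle^2=2\max_{q_\rho(\xi)=1}\langle\xi W,W\rangle^2 .$$
The choice $\xi=1/\sqrt m$ gives the lower bound for $H$, and Lemma \ref{gram} gives the upper bound. By polarization, $\Cal$ is the compression of $2\sum\xi_\nu\otimes\xi_\nu$ to $S^2T^{1,0}$, which gives the bound for $\|\Cal\|$.

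Contract the standard holomorphic volume form of $U^N$ with the $d$ vector fields given by the fixed basis of $\fp$. The resulting holomorphic $n$-form $\Theta$ is horizontal and satisfies $g^*\Theta=(\det g)^N\Theta$. Up to a constant factor, $e^{-N\Phi}\Theta\wedge\overline\Theta$ thus descends to a volume form on $M_N$, whose Ricci form is $N\omega_0$. At a balanced $Z$ we have $\Phi=m$, and $|\Theta|^2$ is the Gram determinant of the $d$ vector fields. The Gram matrix is that of $q_\rho$, because $\tr(\rho[\xi,\xi'])=\tr[\xi,\xi']=0$ for $\xi,\xi'\in\fp$. So this volume form is a constant multiple of $e^h\omega_0^n$, and the formula for $\Ric(\omega_0)$ follows.
\end{proof}

\subsection{Approximate Einstein metrics}

Put $\eps=1/N$. If $\omega=\omega_0+\eps\ddb\varphi$ is positive, then Lemma \ref{quot} gives
\begin{equation}\label{ric}
\Ric(\omega)=N\omega-\ddb E_\eps(\varphi),\qquad E_\eps(\varphi)=\log\frac{\omega^n}{\omega_0^n}+\varphi-h .
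\end{equation}
For $\varphi\in\mathcal S$ we will now write $E_\eps(\varphi)$ as a function on $\Omega$ in which $N$ appears only through $\eps$.

Since $q_\rho$ is nondegenerate, the map $\fp\times\Omega\to\Herm(U)$, $(\xi,\sigma)\mapsto e^\xi\sigma e^\xi$, is a local diffeomorphism at each point $(0,\rho)$. Extend $\varphi$ near $\rho$ by $\tilde\varphi(e^\xi\sigma e^\xi)=\varphi(\sigma)$. Define $P\in\Herm(U)$ and a Hermitian operator $Q$ on $\End U$ by
$$d\tilde\varphi_\rho(Y)=\tr(PY),\qquad d^2\tilde\varphi_\rho(Y,Y^*)=\langle QY,Y\rangle,$$
where the derivatives are extended complex linearly. Both $P$ and $Q$ are linear in $\varphi$, and they are smooth and $K$-equivariant in $\rho\in\Omega$. As $1\in\fp$, the function $\tilde\varphi$ is invariant under scaling, so $\tr(P\rho)=0$. Hence
\begin{equation}\label{euler}
\tr P=d\varphi_\rho(1-\rho).
\end{equation}

Near a balanced point, the pullback of $\varphi$ from $M_N$ to $U^N$ is $Z\mapsto\tilde\varphi(ZZ^*)$. At a balanced $Z$, its Levi form is given by the operator $P+S^*QS$ on $U^N$. Here $P$ acts on each of the $N$ factors, $SW=WZ^*$, and $S^*Y=YZ$. This operator annihilates $\fg Z$, so $\omega^n/\omega_0^n$ is the determinant of $1+\eps P+\eps S^*QS$ on all of $U^N$. The operator $J_\eps=S(1+\eps P)^{-1}S^*$ on $\End U$ is given by $J_\eps Y=(1+\eps P)^{-1}Y\rho$. Using $\det(1+XY)=\det(1+YX)$, we find
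\begin{equation}\label{finite}
E_\eps(\varphi)=\frac1\eps\log\det\nolimits_U(1+\eps P)+\log\det\nolimits_{\End U}(1+\eps QJ_\eps)+\varphi-h .
\end{equation}
The right hand side is a real, $K$-invariant, smooth function of $(\eps,\rho)$ in a neighborhood of $\{0\}\times\Omega$.

\begin{lemma}\label{formal}
For every $k\ge1$ there are $\varphi_0,\dots,\varphi_{k-1}\in\mathcal S$ such that, with $\varphi^\eps=\sum_j\eps^j\varphi_j$, the function $\eps^{-k}E_\eps(\varphi^\eps)$ is smooth near $\{0\}\times\Omega$.
\end{lemma}

\begin{proof}
Use $\tau=\rho-1\in\fp^\perp$ as the coordinate on $\Omega$, and put $\mathcal L\varphi=\varphi-d\varphi_\tau(\tau)$. By \eqref{euler} and \eqref{finite}, the coefficient of $\eps^j$ in $E_\eps(\varphi^\eps)$ is $\mathcal L\varphi_j-f_j$ for $j<k$, where $f_j\in\mathcal S$ depends only on $\varphi_0,\dots,\varphi_{j-1}$. So it suffices to show that $\mathcal L:\mathcal S\to\mathcal S$ is onto.

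By Schur's lemma, $\fp^\perp$ contains no nonzero $K$-invariant vector. Hence every $f\in\mathcal S$ has $df=0$ at $\tau=0$. The integrand in
$$\varphi(\tau)=f(0)-\int_0^1\frac{f(t\tau)-f(0)}{t^2}\,dt$$
is therefore smooth on $[0,1]\times\Omega$, and $\varphi\in\mathcal S$. Integration by parts gives $\mathcal L\varphi=f$.
\end{proof}

Fix $k$, and put
$$\omega_\eps=\omega_0+\eps\ddb\varphi^\eps,\qquad f_\eps=-E_\eps(\varphi^\eps).$$
For a covariant tensor $T$ we write $[T]$ for the supremum of $|T(v_1,\dots,v_j)|$ over all points and all unit vectors.

\begin{lemma}\label{unif}
For large $N$ and $\eps=1/N$, the form $\omega_\eps$ is a K\"ahler metric on $M_N$. Its curvature $R_\eps$, connection $\nabla$ and Calabi operator $\Cal_\eps$ satisfy
\begin{gather*}
[\omega_\eps-\omega_0]+[R_\eps-R_0]\le C\eps,\qquad\|\Cal_\eps\|\le C,\\
[\nabla^jR_\eps]\le C\quad(j\le4),\qquad[\nabla^jf_\eps]\le C\eps^k\quad(j\le5),
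\end{gather*}
where $C$ depends only on $a$, $b$ and $k$.
\end{lemma}

\begin{proof}
Appending zeros to a tuple embeds $M_{9m}$ in $M_N$, compatibly with $\omega_0$ and with functions of $\rho$. The image is a component of the fixed locus of the circle in $\mathrm U(N)$ that rotates the last $N-9m$ coordinates. So it is totally geodesic for every $\mathrm U(N)$-invariant metric.

A balanced tuple and eight tangent vectors are nine linear maps $\CC^N\to U$, whose common kernel has codimension at most $9m$. An element of $\mathrm U(N)$ therefore moves them to a point of $M_{9m}$ and vectors tangent to $M_{9m}$. All the tensors in the statement are invariant and have at most eight arguments. Thus the positivity of $\omega_\eps$ and the bounds for $[\,\cdot\,]$ need only be checked on $M_{9m}$. On this fixed compact manifold they hold because $\omega_\eps$ and $\eps^{-k}f_\eps$ depend smoothly on $\eps$ near $0$.

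Finally, any $\eta\in S^2T^{1,0}$ can be written as $\sum s_i\,e_i\otimes e_i$ with $s_i\ge0$ in an $\omega_0$-unitary frame. Hence
$$|(R_\eps-R_0)(\eta,\overline\eta)|\le C\eps\Big(\sum s_i\Big)^2\le C\eps n|\eta|^2\le Cm|\eta|^2 .$$
Together with Lemma \ref{quot}, this bounds $\Cal_\eps$.
\end{proof}

\subsection{A perturbation theorem in large dimension}

In the next statement $|T|$ is the usual tensor norm, and $\|T\|_k=\sum_{j\le k}\sup|\nabla^jT|$. For tensors with a bounded number of arguments, $\sup|T|$ and $[T]$ agree up to a fixed power of the dimension.

\begin{proposition}\label{pert}
There are absolute constants $\ell$ and $n_0$ with the following property. Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n\ge n_0$. Let $\Gamma$ be a compact group of holomorphic isometries that leaves no nonzero holomorphic vector field invariant. Suppose that $\Ric(\omega)=\omega+\ddb f$ for a $\Gamma$-invariant function $f$, and that
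$$\|\Cal\|\le\tfrac1{10},\qquad\|R\|_4\le n^5,\qquad\|f\|_5\le n^{-\ell}.$$
Then there is a K\"ahler metric $\omega'$ with $\Ric(\omega')=\omega'$ whose curvature $R'$ satisfies $|\omega'-\omega|+|R'-R|\le n^{-3}$.
\end{proposition}

\begin{proof}
We take $\ell\ge1$ and $n$ large, so that $\Ric(\omega)\ge\kappa\omega$ with $\kappa=9/10$. In this proof, $C$ and $c$ denote positive absolute constants, independent of $\ell$, which may change from line to line. Let $\Delta=g^{i\overline j}\partial_i\partial_{\overline j}$, and take $L^2$ norms with respect to the normalized volume.

\smallskip
\emph{Step 1: the nonzero eigenvalues of $-\Delta$ on invariant functions are at least $17/10$.} We argue in the manner of Calabi and Vesentini \cite{CV}. The Nakano curvature form of $TX\otimes\det TX$ is the sum of a Ricci term and of the form of $\Cal$ on the symmetric part of $TX\otimes TX$. It is thus at least $\kappa-1/10=4/5$. The Bochner--Kodaira--Nakano inequality \cite[Chapter VII]{Demailly} gives
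$$\|\dbar\eta\|_{L^2}^2+\|\dbar^*\eta\|_{L^2}^2\ge\tfrac45\|\eta\|^2_{L^2}$$
for $TX$-valued $(0,1)$-forms $\eta$. So the nonzero eigenvalues of $\dbar^*\dbar$ on vector fields are at least $4/5$.

Let $-\Delta u=\lambda u$ with $u$ invariant and nonconstant, and let $V=g^{i\overline j}u_{\overline j}\,\partial_i$. The orthogonal projection of $V$ to the holomorphic vector fields is invariant, hence zero. By Bochner's formula,
$$\tfrac45\|V\|_{L^2}^2\le\|\dbar V\|_{L^2}^2=\|\Delta u\|_{L^2}^2-\int\Ric(V,\overline V)\le(\lambda-\kappa)\|V\|_{L^2}^2 .$$
Thus $\lambda\ge17/10$.

\smallskip
\emph{Step 2: for invariant $u$ we have}
\begin{equation}\label{inverse}
\|u\|_0\le n^C\|(\Delta+1)u\|_0 .
\end{equation}
Since $\Delta$ is half the Riemannian Laplacian, Wang's Harnack inequality (\cite{Wang}; see also \cite[Section 5.6]{BGL}) reads
$$(e^{t\Delta}u)^2(x)\le(e^{t\Delta}u^2)(y)\,\exp\Big(\frac{\kappa\operatorname{dist}(x,y)^2}{e^{\kappa t}-1}\Big).$$
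By Myers' theorem, $\kappa\operatorname{dist}(x,y)^2\le2\pi^2n$. Define $t_0$ by $e^{\kappa t_0}=1+2\pi^2n$. Integrating in $y$ gives $\|e^{t_0\Delta}u\|_0\le2\|u\|_{L^2}$. Put $v=(\Delta+1)u$. Step 1 gives $\|u\|_{L^2}\le2\|v\|_0$, and
$$u=e^{t_0}e^{t_0\Delta}u-\int_0^{t_0}e^te^{t\Delta}v\,dt .$$
Hence $\|u\|_0\le5e^{t_0}\|v\|_0$, which proves \eqref{inverse}.

\smallskip
\emph{Step 3: a priori estimates.} Put $\omega_u=\omega+\ddb u$. Suppose that $u$ is an invariant solution of
\begin{equation}\label{path}
\log\frac{\omega_u^n}{\omega^n}+u=tf,\qquad0\le t\le1,
\end{equation}
with $\|u\|_4\le\delta$, where $\delta\le n^{-2}$.

Let $L=\frac12g_u^{i\overline j}(\nabla_i\nabla_{\overline j}+\nabla_{\overline j}\nabla_i)$, where $\nabla$ is the connection of $\omega$. Its ellipticity constants are absolute. Differentiate \eqref{path} $k$ times, for $k=4,5$, and commute derivatives. This expresses $L\nabla^ku$ as $t\nabla^kf-\nabla^ku$ plus a bounded number of contractions of copies of $g_u^{-1}$ and of the complex structure with
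$$\nabla^jR\otimes\nabla^{k-j}u\quad(j<k)\qquad\text{or}\qquad\nabla^{i_1+2}u\otimes\dots\otimes\nabla^{i_r+2}u,$$
where $r\ge2$, each $i_\nu\ge1$, and $\sum i_\nu=k$. A contraction costs at most a power of $n$. Therefore
$$|L\nabla^4u|\le n^C(1+|\nabla^5u|),\qquad|L\nabla^5u|\le n^C(1+|\nabla^5u|+|\nabla^6u|).$$
Since $L|T|^2\ge c|\nabla T|^2-2|T||LT|$, Young's inequality gives
$$L|\nabla^4u|^2\ge c|\nabla^5u|^2-n^C,\qquad L|\nabla^5u|^2\ge-n^C(1+|\nabla^5u|^2).$$
Apply the maximum principle to $|\nabla^5u|^2+n^{C+1}|\nabla^4u|^2$. We obtain
\begin{equation}\label{five}
\|u\|_5\le n^C .
\end{equation}

Landau's inequality $\sup|\phi'|^2\le4\sup|\phi|\sup|\phi''|$ on $\mathbb R$, applied along geodesics to the components of a tensor in a parallel frame, gives $[\nabla T]^2\le4[T][\nabla^2T]$. By iteration,
\begin{equation}\label{interp}
\|u\|_2^2\le n^C\|u\|_0\|u\|_4,\qquad\|u\|_4\le n^C\|u\|_0^{1/5}\|u\|_5^{4/5}.
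\end{equation}
Since $|\log(1+x)-x|\le x^2$ for $|x|\le1/2$, equation \eqref{path} implies $|(\Delta+1)u|\le n^{-\ell}+C|\nabla^2u|^2$. By \eqref{inverse} and \eqref{interp},
$$\|u\|_0\le n^C\big(n^{-\ell}+\delta\|u\|_0\big).$$
Now fix $\delta=n^{-p}$. Here $p\ge2$ is an absolute constant, so large that the last term can be absorbed and that $\|u\|_4\le\delta$ implies $|\omega_u-\omega|+|R(\omega_u)-R|\le n^{-3}$. Then $\|u\|_0\le n^{C-\ell}$. By \eqref{five} and \eqref{interp}, $\|u\|_4\le n^{C-\ell/5}$. We choose $\ell$ so that this is at most $\delta/2$.

\smallskip
\emph{Step 4: the continuity method.} Let $I$ be the set of $t\in[0,1]$ for which \eqref{path} has a smooth invariant solution with $\|u\|_4\le\delta$. It contains $0$, and it is closed by \eqref{five} and elliptic regularity.

For such a solution, the metrics $\omega_u$ and $\omega$ and their volume forms agree up to factors $1+O(1/n)$. By Step 1 and the Rayleigh quotient, the first nonzero eigenvalue of $-\Delta_{\omega_u}$ on invariant functions exceeds $1$. So the linearization $\Delta_{\omega_u}+1$ is an isomorphism from invariant $C^{4,1/2}$ functions to invariant $C^{2,1/2}$ functions. As $\|u\|_4\le\delta/2$ by Step 3, the implicit function theorem shows that $I$ is open. Hence $1\in I$, and the solution at $t=1$ gives the required metric $\omega'=\omega_u$.
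\end{proof}

\subsection{End of the proof}

Fix $k>\ell$ in Lemma \ref{formal}. We apply Proposition \ref{pert} with $X=M_N$, $\Gamma=\mathrm U(N)$, $\omega=N\omega_\eps$ and $f=f_\eps$. The equation for $\Ric(\omega)$ is \eqref{ric}, and the condition on vector fields is in Lemma \ref{alg}. Since $N\le n\le mN$, Lemma \ref{unif} gives
$$\|\Cal\|\le C/N,\qquad\|R\|_4\le Cn^4,\qquad\|f\|_5\le CN^{-k}$$
for the metric $\omega$. In the last bound, the factor $(2n)^{j/2}$ lost in passing from $[\nabla^jf]$ to $|\nabla^jf|$ is recovered by the rescaling of the metric. So all hypotheses hold for large $N$.

Let $g$ be the metric with K\"ahler form $\omega'/N$. Then $\Ric(g)=Ng$. In the tensor norm of $\omega_\eps$, the metric $g$ and its curvature differ from $\omega_\eps$ and $R_\eps$ by $O(N^{-2})$. The bounds for $H$ and $\Cal$ now follow from Lemmas \ref{quot} and \ref{unif}. By Lemma \ref{alg}, $TM_N$ is not nef, whereas the tangent bundle of a homogeneous manifold is globally generated. Theorem \ref{main} is proved.

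\section{Proof of Theorem \ref{low}}

We first recall the metric of \cite{Sakane, KS}. Put $p=k+1$. For $x\in[-1,1]$ let
$$f_1=p+x,\qquad f_2=p-x,\qquad y=f_1f_2,\qquad\psi(x)=\frac{y^p-(p^2-1)^p}{2p\,y^k}.$$
Then $\psi>0$ on $(-1,1)$, $\psi(\pm1)=0$, and
$$(\psi y^k)'=-xy^k,\qquad\psi'=-x\gamma,\qquad\text{where}\quad\gamma=\frac1p\Big(1+k\Big(\frac{p^2-1}{y}\Big)^p\Big).$$
Note that $0<\gamma\le1$, that $\gamma(\pm1)=1$, and that $x\gamma'>0$ for $x\ne0$.

Let $z_1,z_2\in\CC^k$ be affine coordinates on the base, let $e^\zeta$ be the fiber coordinate on $\OO(-1,1)$, and put
$$u_i=\log(1+|z_i|^2),\qquad t=\zeta+\overline\zeta+u_1-u_2 .$$
Choose $F(t)$ such that $x=F'(t)\in(-1,1)$ satisfies $dx/dt=\psi(x)$. The metric is
$$\omega=\ddb\Psi,\qquad\Psi=p(u_1+u_2)+F(t).$$
It extends to a K\"ahler metric on the $\PP^1$-bundle because $\psi(\pm1)=0$ and $\psi'(\pm1)=\mp1$. Its determinant is $\psi y^ke^{-p(u_1+u_2)}$, a constant multiple of $e^{-\Psi}$, so $\Ric(\omega)=\omega$.

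To estimate $H$ we absorb the mixed terms into the base and fiber terms, as is done for other metrics on projective bundles in \cite{Hitchin, AHZ, YZ}. By symmetry it suffices to work at $z_1=z_2=0$, where the metric is diagonal with entries $\psi,f_1,f_2$. Let $V=(v_0,v_1,v_2)$ be a tangent vector in the coordinates $(\zeta,z_1,z_2)$. Put $s=\psi|v_0|^2$ and $n_i=|v_i|^2$, so that $|V|^2=s+f_1n_1+f_2n_2$. Expanding $\Psi$, we find
\begin{align*}
\Psi_{V\overline VV\overline V}={}&F^{(4)}|v_0|^4+4F'''|v_0|^2(n_1-n_2)+2F''(n_1-n_2)^2\\
&-2f_1n_1^2-2f_2n_2^2,
\end{align*}
together with
$$\Psi_{VV\overline\zeta}=F'''v_0^2,\qquad\Psi_{VV\overline z_1}=2F''v_0v_1,\qquad\Psi_{VV\overline z_2}=-2F''v_0v_2 .$$
Here $F''=\psi$, $F'''=\psi\psi'$ and $F^{(4)}=\psi(\psi\psi''+\psi'^2)$. Therefore
\begin{align*}
R_{V\overline VV\overline V}={}&-\psi''s^2-4\psi's(n_1-n_2)+4\psi s\Big(\frac{n_1}{f_1}+\frac{n_2}{f_2}\Big)\\
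&+2f_1n_1^2+2f_2n_2^2-2\psi(n_1-n_2)^2 .
\end{align*}
This expression is unchanged if we replace $x$ by $-x$ and exchange $n_1$ and $n_2$. So we may assume $x\le0$, and then $0\le\psi'\le1$. The function $f_1-\psi$ is nondecreasing and equals $k$ at $x=-1$. Thus $f_2-\psi\ge f_1-\psi\ge2$, and
$$R_{V\overline VV\overline V}\ge-\psi''s^2-4\psi'sn_1+4n_1^2+4n_2^2 .$$
On the closed interval $[-1,0]$ we have $-\psi''=\gamma+x\gamma'>x^2\gamma^2=\psi'^2$. The right hand side is therefore a positive definite quadratic form in $(s,n_1,n_2)$, uniformly in $x$. So $H$ has a positive lower bound on a dense open set, and by continuity it is positive everywhere.

A line in the first factor of the zero section has $\OO(-1)$ as a quotient of the restricted tangent bundle. So the manifold is not homogeneous, and neither is its product with a projective space. Products preserve the conditions $\Ric(\omega)=\omega$ and $H>0$. Taking $k=2$ and multiplying by $\PP^{n-5}$, we obtain a member of $\mathcal E_n\setminus\mathcal K_n$ for every $n\ge5$. Theorem \ref{low} is proved.

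\end{document}
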